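# Extension of adjoint sections on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which sections of a twisted log pluricanonical bundle extend from a simple normal crossing divisor in a compact Kähler manifold, under a single pseudoeffectivity hypothesis. This removes projectivity, the plt condition, effectivity and the support condition from the extension theorem of Demailly–Hacon–Păun. In the nef case we extend cohomology classes of every degree from multiplier ideal subspaces, with no log canonicity assumption. The main step answers a question of Cao and Păun on currents with minimal singularities.

## 1. Introduction

### Previous results

Let $X$ be a projective manifold and $S+B$ a simple normal crossing (snc) $\mathbb Q$-divisor with $S=\lfloor S+B\rfloor$ prime. Suppose that
$$K_X+S+B\sim_{\mathbb Q}D\ge0,\qquad S\subset\operatorname{Supp}D\subset\operatorname{Supp}(S+B),\qquad S\not\subset N_\sigma(K_X+S+B).$$
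Demailly, Hacon and Păun [DHP, Theorem 1.7] proved that a section of $m(K_X+S+B)|_S$, $m\ge 2$, extends to $X$ if it vanishes along an obstruction divisor $m\Xi$. They conjectured a version for nef dlt pairs. The subsequent progress is as follows.

- Gongyo and Matsumura [GM] allowed $X$ to be Kähler and $S$ reducible, assuming that there is a semipositive metric with zero Lelong numbers on $S$.
- Chan and Choi [CC] removed the condition $\operatorname{Supp}D\subset\operatorname{Supp}(S+B)$ in the projective plt case.
- The OpenAI manuscript [O1] shows that minimal metrics of nef projective klt adjoint divisors have zero Lelong numbers, and [O2] announces log abundance. We know these manuscripts through [CP] and do not use their results.
- Cao and Păun [CP, Theorem 1.1] proved extension, for sufficiently divisible $m$, for projective $\mathbb Q$-factorial dlt pairs with $K+\Delta$ nef and $K+(1-\delta)\Delta$ pseudoeffective. They bound the Lelong numbers of minimal metrics on projective klt pairs, and ask in [CP, §4] for the Kähler analogue.

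### New results

Throughout, $(X,\omega)$ is a connected compact Kähler manifold of dimension $n$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and normalize Lelong numbers by $\nu(\log|z|^2,0)=1$. A local potential of a closed positive $(1,1)$-current $T$ is denoted $\varphi_T$. The multiplier ideal $\mathcal I(T)=\mathcal I(\varphi_T)$ consists of the germs $f$ with $|f|^2e^{-\varphi_T}\in L^1_{\rm loc}$.

For a pseudoeffective class $\alpha$ with smooth representative $\theta$, and $t\geq0$, set
$$\alpha_t=\alpha+t\{\omega\},\qquad \theta_t=\theta+t\omega,\qquad V_t=\sup\{v\le0: v\text{ is }\theta_t\text{-psh}\}.$$
Then $V_t\downarrow V_0$ as $t\downarrow0$. For a prime divisor $E$ over $X$, let $\nu(\cdot,E)$ be the generic Lelong number of the pullback along $E$. The Nakayama–Boucksom multiplicity is
$$\sigma_E(\alpha)=\lim_{t\downarrow0}\nu(V_t,E)\le\nu(V_0,E).$$
If $S_i\subset X$ is a smooth prime divisor with $\sigma_{S_i}(\alpha)=0$, then $V_t|_{S_i}\not\equiv-\infty$ for $t>0$, by Demailly's regularization. For a prime divisor $G$ over $S_i$ we then put
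$$\sigma_G(\alpha\|S_i)=\lim_{t\downarrow0}\nu(V_t|_{S_i},G).$$

**Theorem 1.** Let $S+B$ be an snc $\mathbb R$-divisor, with $B\ge0$ and $S=\sum S_i=\lfloor S+B\rfloor$ reduced and having no component in common with $B$. Let $\Theta$ be a closed positive $(1,1)$-current with zero Lelong numbers, and put
$$\alpha=c_1(K_X)+\{S+B\}+\{\Theta\}.$$
Assume that $\alpha-\varepsilon\{S\}$ is pseudoeffective for some $\varepsilon>0$. Let $L$ be a line bundle with $c_1(L)=m\alpha$ for a real number $m>1$. For $u\in H^0(S,L|_S)$ the following are equivalent.

(a) The section $u$ extends to $X$.

(b) The section $u$ vanishes on each $S_i$ with $\sigma_{S_i}(\alpha)>0$, and $\operatorname{ord}_Gu\ge m\,\sigma_G(\alpha\|S_i)$ for every prime divisor $G$ over any other $S_i$.

(c) Condition (b) holds with $\sigma_G(\alpha\|S_i)$ replaced by $\min\{\sigma_G(\alpha\|S_i),b_G\}$, where $-b_G$ is the discrepancy of $G$ for $(S_i,(S-S_i+B)|_{S_i})$.

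This contains [DHP, Theorem 1.7]. On the resolution used there, $b_G\le0$ when $G$ is exceptional over $\widetilde S$. For $G\subset\widetilde S$, the coefficient of $\Xi-\widetilde E|_{\widetilde S}$ is at least $\min\{\sigma_G(\alpha\|S),b_G\}$. So their hypothesis implies (c).

For the next two theorems, $T$ is any closed positive $(1,1)$-current and $\alpha=c_1(K_X)+\{T\}$. We assume:

**(H)** There is a closed positive current $R\in\alpha$ with $e^{\varphi_R-\varphi_T}\in L^p_{\rm loc}$ for some $p>1$.

Condition (H) holds in each of these cases:

- $\alpha$ is pseudoeffective and $\mathcal I(T)=\mathcal O_X$, by openness.
- $T=[S+B]+\Theta$ is as in Theorem 1. Take $R\ge\varepsilon[S]$.
- $K_X$ is pseudoeffective and $T$ is arbitrary. Take $R\ge T$.

**Theorem 2.** Assume (H), and let $\alpha$ be nef. Let $Z$ be the possibly nonreduced subspace defined by $\mathcal I(T)$. If $c_1(L)=m\alpha$ with $m>1$, then
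$$H^q(X,L)\to H^q(Z,L|_Z)$$
is surjective for every $q\ge0$.

For example, let $K_X$ be pseudoeffective and let $D$ be any effective integral divisor with $K_X+D$ nef. Then all cohomology classes of $m(K_X+D)|_D$ extend to $X$ for every integer $m\geq2$.

**Theorem 3.** Assume (H). Then $\nu(V_0,E)=\sigma_E(\alpha)$ for every prime divisor $E$ over $X$. In particular, if $\alpha$ is nef, then $V_0$ has zero Lelong numbers.

Taking $T$ to be a klt divisor and $E$ the exceptional divisor over a point answers the question of Cao and Păun affirmatively. We also obtain the conjecture of [DHP] for log canonical Kähler pairs.

**Corollary 4.** Let $(Z,\Delta)$ be a compact Kähler log canonical pair with reduced non-klt locus $W$. Suppose that $K_Z+\Delta$ is nef and $K_Z+\Delta\sim_{\mathbb Q}D\ge0$ with $W\subset\operatorname{Supp}D$. If $m\ge2$ and $m(K_Z+\Delta)$ is Cartier, then every section of $m(K_Z+\Delta)|_W$ extends to $Z$.

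### Scope and method

The hypotheses do not force $\alpha$ to be numerically semiample, so abundance does not yield the twisted statements. For instance, there are nine-point blow-ups $X_0$ of $\mathbb P^2$ with $-K_{X_0}$ semipositive but not numerically semiample [Br]. One may take $X=X_0\times\Gamma$ with $\Gamma$ elliptic, $S=X_0\times\{\mathrm{pt}\}$, and $\Theta$ pulled back from $2c_1(X_0)$.

Three of the hypotheses cannot be dropped.

- Extension fails for $m=1$ when $S$ is a point on an elliptic curve.
- Without the pseudoeffectivity of $\alpha-\varepsilon\{S\}$, it fails for two points on $\mathbb P^1$.
- Theorem 3 fails without (H). On the ruled surface of [DPS1, Example 1.7] one has $K_X=-2C$, and $[C]$ is the only positive current in the nef class $\{C\}$. Take $T=3[C]$.

As in [O1, CP], we play a pole of $V_0$ against the smallness of a sublevel set. Their extremal sections are unavailable on a Kähler manifold, and we use convexity of entropy along geodesics instead (Proposition 3.1).

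Two inputs are recent preprints, and both are needed only for nonprojective $X$. Tosatti's Morse inequality [To] enters the non-nef case of Theorem 3, and hence Theorem 1 and Corollary 4. The Kähler minimal model theorem of Hacon and Xie [HX] enters only the implication (c)$\Rightarrow$(b). Theorem 2 uses neither.

## 2. Standard facts

We write $|\mathfrak a|^2=\sum|g_j|^2$ for local generators $g_j$ of a coherent ideal $\mathfrak a$.

**Integrability** [D1, GZ]. If $\nu(\varphi,x)<1$, then $e^{-\varphi}$ is integrable near $x$ (Skoda). For a fixed smooth form $\theta$ there is $\gamma>0$ such that $\int e^{-\gamma v}\omega^n$ is uniformly bounded over all $\theta$-psh $v$ with $\sup v=0$. If $\varphi$ is quasi-psh and $\mathfrak a=\mathcal I(k\varphi)$, then locally
$$k\varphi\le\log|\mathfrak a|^2+O(1),\qquad |\mathfrak a|^2e^{-k\varphi}\in L^1. \tag{2.1}$$
Strong openness [GuZ] says that $\mathcal I(\varphi)=\bigcup_{p>1}\mathcal I(p\varphi)$.

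**Volumes** [BEGZ]. In a big class, currents $Q$ with minimal singularities maximize the nonpluripolar masses $\int\langle Q^n\rangle$ and $\int\langle Q^{n-1}\rangle\wedge\omega$. The first maximum is the volume. It is continuous, invariant under modifications, and equal to $P^n$ on a nef class $P$. For nef classes $P_1,P_2$ on a compact Kähler manifold,
$$\operatorname{vol}(P_1-P_2)\ge P_1^n-nP_1^{n-1}\cdot P_2. \tag{2.2}$$
This is due to Witt Nyström [WN] for projective manifolds and to Tosatti [To, Theorem 1.1] in general.

**Energies and geodesics** [GZ, BB, BDL]. Let $(Y,\Omega)$ be compact Kähler with $\mathsf V=\int\Omega^n$. For bounded $\Omega$-psh $v$, put $\Omega_v=\Omega+dd^cv$, $\operatorname{MA}(v)=\Omega_v^n/\mathsf V$, and
$$\mathcal E(v)=\frac1{(n+1)\mathsf V}\sum_{j=0}^n\int v\,\Omega_v^j\wedge\Omega^{n-j},\qquad \mathcal E_Q(v)=\frac1{\mathsf V}\sum_{j=0}^{n-1}\int v\,Q\wedge\Omega_v^j\wedge\Omega^{n-1-j}.$$
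Here $Q$ is a difference of closed positive $(1,1)$-currents. Stokes' formula and Bedford–Taylor monotone convergence give
$$\mathcal E(u)-\mathcal E(v)\ge\int(u-v)\operatorname{MA}(u),\qquad \mathcal E_{dd^cf}(v)=\int f\,(\operatorname{MA}(v)-\operatorname{MA}(0)), \tag{2.3}$$
where $f$ is a difference of quasi-psh functions. For $Q\ge0$ they give
$$|\mathcal E_Q(u)-\mathcal E_Q(v)|\le\frac{n\,\{Q\}\cdot\{\Omega\}^{n-1}}{\mathsf V}\,\|u-v\|_\infty. \tag{2.4}$$

The geodesic $(u_\tau)_{0\le\tau\le r}$ between bounded potentials $u_0,u_r$ is the upper envelope of the subgeodesics with smaller boundary values. It is Lipschitz in $\tau$ with constant $\|u_r-u_0\|_\infty/r$. Along it:

- $\mathcal E$ is affine.
- $\mathcal E_Q$ is convex if $Q\geq0$. Along a smooth subgeodesic $U$, its $dd^c$ is the fibre integral of $Q\wedge(\Omega+dd^cU)^n/\mathsf V$. The general case follows by decreasing approximation.
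- $\operatorname{Ent}(\operatorname{MA}(\cdot)\,|\,\operatorname{MA}(0))-\mathcal E_{\operatorname{Ric}\Omega}$ is convex, where $\operatorname{Ent}$ is relative entropy. This is the convexity of the K-energy [BB, BDL].

A probability measure with $L^p$ density, $p>1$, equals $\operatorname{MA}(v)$ for a bounded $v$ [Ko]. For smooth $g$, let $\mathsf P(g)$ be the largest $\Omega$-psh function below $g$. Then $\Omega+dd^cg\ge0$ on the contact set $\{\mathsf P(g)=g\}$, and by [Be],
$$\operatorname{MA}(\mathsf P(g))=\mathbf 1_{\{\mathsf P(g)=g\}}(\Omega+dd^cg)^n/\mathsf V. \tag{2.5}$$

## 3. Two estimates in a Kähler class

Let $\mu=e^f\operatorname{MA}(0)$ be a probability measure on $(Y,\Omega)$ with $L^p$ density, $p>1$. Assume that
$$\operatorname{Ric}\mu:=\operatorname{Ric}\Omega-dd^cf=T'-R',$$
where $T'$ and $R'$ are closed positive currents. Let $v_0$ be a bounded solution of $\operatorname{MA}(v_0)=\mu$.

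**Proposition 3.1.** Let $y\in Y$ and $\Lambda\ge1$ satisfy
$$\{R'\}\cdot\{\Omega\}^{n-1}\le\Lambda\mathsf V,\qquad \nu(R',y)\le\Lambda,\qquad \nu(v,y)\le\Lambda\ \text{ for all $\Omega$-psh }v.$$
If $w\le v_0$ is $\Omega$-psh and $\nu(w,y)\ge c>0$, then for every $M>0$,
$$\mu\{w<v_0-M\}\ge\delta(n,\Lambda,c,M)>0.$$

*Proof.* Put $H(v)=\operatorname{Ent}(\operatorname{MA}(v)\,|\,\mu)$. By (2.3),
$$H+\mathcal E_{R'}=\operatorname{Ent}(\operatorname{MA}(\cdot)\,|\,\operatorname{MA}(0))-\mathcal E_{\operatorname{Ric}\Omega}+\mathcal E_{T'}+\text{const}.$$
Hence $H+\mathcal E_{R'}$ is convex along geodesics.

Choose coordinates $z$ centred at $y$ and a cutoff $0\le\chi\le1$, supported in $\{|z|^2<1/2\}$ and equal to $1$ near $y$. For $r\ge1$ put
$$g_r=\chi\log(|z|^2+e^{-r})\in[-r,0],\qquad v_r=\mathsf P(cg_r).$$
The symbols $O(1)$ and $o(1)$ refer to $r\to\infty$ and may depend on all the data. We have
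$$-cr\le v_r\le0,\qquad v_r\ge w-O(1). \tag{3.1}$$

*Step 1: the energy of $v_r$.* Put $b=\Lambda+2>c$ and $v'_r=\mathsf P(bg_r)$. We claim that $\sup v'_r\le-r$ for large $r$.

Otherwise, along a sequence, the function $\tilde v_r=v'_r-\sup v'_r$ is at most $-(\Lambda+1)r+O(1)$ on $\{|z|^2\le e^{-r}\}$. The supremum of a psh function over a ball is convex in the logarithm of the radius. Hence $\tilde v_r\le(\Lambda+1)\log|z|^2+O(1)$ near $y$ wherever $|z|^2\ge e^{-r}$. An $L^1$ cluster value then has Lelong number at least $\Lambda+1$ at $y$, a contradiction.

The function $(c/b)v'_r$ is $\Omega$-psh and lies below $cg_r$. So the contact set of $v'_r$ is contained in that of $v_r$. By (2.5), $\operatorname{MA}(v_r)\ge(c/b)^n\operatorname{MA}(v'_r)$, and $v_r=(c/b)v'_r$ on the support of $\operatorname{MA}(v'_r)$. Since $v_r\le0$,
$$\mathcal E(v_r)\le\frac1{n+1}\int v_r\operatorname{MA}(v_r)\le-\kappa r,\qquad \kappa=\frac{(c/b)^{n+1}}{n+1}. \tag{3.2}$$

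*Step 2: the entropy of $v_r$.* By (2.5), the density of $\operatorname{MA}(v_r)$ is $O(e^{nr})$ everywhere and $O(1)$ outside any fixed neighbourhood of $y$. Let $a\le0$ be a global quasi-potential of $R'$, so that $f\ge a-O(1)$. By Skoda's theorem, $e^{-a/(2\Lambda)}$ is integrable near $y$. The inequality
$$-a\le2\Lambda\big(nr+e^{-nr}e^{-a/(2\Lambda)}\big)$$
therefore gives $\int(-a)\operatorname{MA}(v_r)\le2n\Lambda r+O(1)$. Thus
$$H(v_r)\le nr+2n\Lambda r+O(1)\le3n\Lambda r+O(1). \tag{3.3}$$

*Step 3: the geodesic.* Join $v_0$ to $v_r$ by a geodesic on $[0,r]$. Let $u$ be its value at the fixed time $\tau=2M/\kappa$. The path $s\mapsto w-Cs/r$ is a subgeodesic for any constant $C$, so (3.1) gives
$$\|u-v_0\|_\infty\le c\tau+o(1),\qquad u\ge w-o(1).$$
We have $H(v_0)=0$ and $c\le\Lambda$. Convexity, (2.4) and (3.3) yield
$$H(u)\le3n\Lambda\tau+2n\Lambda c\tau+o(1)\le5n\Lambda^2\tau+o(1).$$

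Let $A=\{w<v_0-M\}$. Since $\mathcal E$ is affine, (2.3) and (3.2) give
$$-M-c\tau\operatorname{MA}(u)(A)-o(1)\le\int(u-v_0)\operatorname{MA}(u)\le-\kappa\tau+o(1).$$
Hence $\operatorname{MA}(u)(A)\ge\kappa/(2c)-o(1)$. Jensen's inequality on $A$ and its complement gives
$$\operatorname{MA}(u)(A)\log\frac1{\mu(A)}\le H(u)+\log2.$$
Letting $r\to\infty$, we obtain $\log(1/\mu(A))\le(2c/\kappa)(5n\Lambda^2\tau+\log2)$. ∎

The next lemma is a relative form of Kołodziej's estimate. The use of an auxiliary equation follows Guo–Phong–Tong [GPT] and Guedj–Lu [GL].

**Lemma 3.2.** Let $\rho$ be quasi-psh. Suppose that $\int e^{-\gamma(v+\rho)}d\mu\le C$ for all $\Omega$-psh $v$ with $\sup(v+\rho)=0$. Normalize $v_0$ by $\sup(v_0+\rho)=0$. Then every $\Omega$-psh $v$ with $v+\rho\le0$ satisfies $v\le v_0+M_0$, where $M_0$ depends only on $n,\gamma,C$.

*Proof.* Let $W$ be the upper envelope of these functions $v$. It is bounded, and $W+\rho\le0$. Put $A_s=\{v_0<W-s\}$ and $h(s)=\mu(A_s)$. Then $h(s)\le Ce^{-\gamma s}$.

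Suppose that $\epsilon=2h(s)^{1/n}\in(0,1]$. Solve $\operatorname{MA}(v)=\mathbf 1_{A_s}\mu/h(s)$ with $\sup(v+\rho)=0$, and put $u=\epsilon v+(1-\epsilon)W-s$. Since $v\le W$, the set $\{v_0<u\}$ lies in $A_s$, where $\operatorname{MA}(u)\ge2^n\mu$. By the comparison principle, $\mu\{v_0<u\}=0$.

Thus $v_0-W+s\ge\epsilon(v-W)\ge\epsilon(v+\rho)$ almost everywhere, and
$$h(s+\sqrt\epsilon)\le Ce^{-\gamma/\sqrt\epsilon}.$$
The right side is at most $h(s)/2$ once $s\ge s_0(n,\gamma,C)$. When we iterate from $s_0$, the increments $\sqrt\epsilon$ are bounded by a geometric sequence. So $h(M_0)=0$ for a controlled $M_0$. Hence $W\le v_0+M_0$ almost everywhere, and therefore everywhere. ∎

## 4. Fujita approximations

To apply Proposition 3.1 to a class that is not nef, we need Fujita approximations with control of the canonical divisor. Such approximations were conjectured by Chi Li and constructed for line bundles in [Tr]; see also [TY] for the transcendental setting. We give a direct proof of the statement we need.

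The first lemma is Demailly's regularization [D1], carried out with first jets.

**Lemma 4.1.** There is a constant $A=A(X,\omega)$ with the following property. Let $Q$ be a closed positive $(1,1)$-current and $\mathfrak a=\mathcal I(Q)$. Let $\mathfrak a'$ be the ideal generated by the sections of $\mathfrak a$ and their first derivatives. For each $\mathfrak b\in\{\mathfrak a,\mathfrak a'\}$, the class $\{Q\}+A\{\omega\}$ contains a positive current with local potentials $\log|\mathfrak b|^2+O(1)$.

*Proof.* Fix finitely many relatively compact coordinate balls $U_i=\{|z^i|<3\}$ whose concentric unit balls cover $X$. Put $U_i'=\{|z^i|<2\}$. Write $Q=\vartheta+dd^c\varphi$, with $\vartheta$ smooth and equal to $dd^ch_i$ near $\overline{U_i}$.

Let $(f_l)$ be an orthonormal basis of the holomorphic functions in $L^2(U_i,e^{-\varphi-h_i})$, and put
$$\psi_i=\log\sum_l\big(|f_l|^2+\epsilon^2|df_l|^2\big)-h_i.$$
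Take $\epsilon=0$ if $\mathfrak b=\mathfrak a$. Otherwise take $\epsilon>0$ so small that $\epsilon|\partial(h_i-h_j)|\le1$ on all overlaps. The function $\psi_i$ is $\vartheta$-psh, and by coherence it equals $\log|\mathfrak b|^2+O(1)$ on $U_i'$. Up to a factor $n+1$, the sum is the supremum of $|f|^2+\epsilon^2|df|^2$ over all $f$ of norm one.

We claim that $\psi_i\le\psi_j+C$ on $U_i'\cap U_j'$, with $C>0$ independent of $Q$. Around a point $x$ of this set, take a ball of fixed radius in $U_i\cap U_j$ and a cutoff $\chi$ supported in it, equal to $1$ on the half ball. On this ball, $h_j-h_i=2\operatorname{Re}g$ with $g$ holomorphic.

Given $f$ of norm one on $U_i$, solve $\bar\partial v=\bar\partial(\chi fe^g)$ on $U_j$ by Hörmander's theorem, with weight
$$\varphi+h_j+(n+1)\log|z^j-z^j(x)|^2.$$
The holomorphic function $\chi fe^g-v$ has uniformly bounded norm and the same $1$-jet at $x$ as $fe^g$. Since $\epsilon|dg|\le1$, the claim follows.

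Now put
$$\psi(x)=\max\{\psi_i(x)+C(1-|z^i(x)|^2):x\in U_i'\}.$$
By the claim, the $i$-th term can be omitted near $\partial U_i'$. So $\psi$ is $(\vartheta+A\omega)$-psh for a uniform $A$, and it has the required singularities. ∎

**Proposition 4.2.** Let $\alpha$ be pseudoeffective and let $X'\to X$ be a composition of blow-ups with smooth centres. For all but countably many $t>0$, there exist $s\in[0,t)$, a further such composition $\pi:Y\to X'\to X$, and an $\mathbb R$-divisor $N\ge0$ on $Y$ such that:

1. $[N]\le\pi^*(\theta_t+dd^cV_t)$;
2. $P=\pi^*\alpha_{t+s}-\{N\}$ is nef;
3. $(\pi^*\alpha+K_{Y/X})\cdot P^{n-1}<2P^n$.

*Proof.* If $\alpha$ is nef, take $Y=X'$, $s=0$ and $N=0$.

In general, put $Q_t=\theta_t+dd^cV_t$ and $\beta(t)=\int\langle Q_t^{n-1}\rangle\wedge\omega$. The function $\beta$ is nondecreasing. Fix a point $t$ where it is continuous.

Apply Lemma 4.1 to $kQ_t$ for a large integer $k$. Choose $Y$ so that $\mathfrak a\mathcal O_Y=\mathcal O(-F)$ and $\mathfrak a'\mathcal O_Y=\mathcal O(-F')$. Then $0\le F'\le F$. Put $s=A/k$ and $N=F/k$. The classes
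$$P=\pi^*\alpha_{t+s}-\{F\}/k,\qquad P'=\pi^*\alpha_{t+s}-\{F'\}/k$$
contain positive currents with bounded potentials, so they are nef. Property 1 follows from (2.1). It remains to prove property 3 for large $k$.

*Step 1: $(F-F')\cdot P^{n-1}\to0$.* The positive current $\pi^*(Q_t+s\omega)-[N]$ lies in $P$. Hence
$$P^n\ge\operatorname{vol}(\alpha_t)+ns\,\beta(t). \tag{4.1}$$
By (2.2),
$$\operatorname{vol}(\alpha_t)\ge\operatorname{vol}(P'-s\pi^*\{\omega\})\ge P'^n-ns\,\beta(t+s).$$
Since $P'-P$ is effective and both classes are nef,
$$(F-F')\cdot P^{n-1}\le k(P'^n-P^n)\le nA\big(\beta(t+s)-\beta(t)\big)\longrightarrow0.$$

*Step 2: $K_{Y/X}\cdot P^{n-1}\le n(F-F')\cdot P^{n-1}$.* Let $G$ be a $\pi$-exceptional prime divisor with $G\cdot P^{n-1}>0$, and put $d=\operatorname{ord}_G(F-F')$. The class $P$ is pulled back from the blow-up of $\mathfrak a$, so $G$ is not contracted on that blow-up. In particular, $\operatorname{ord}_GF>0$.

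Near the image of a general point of $G$, choose coordinates $z_i$ and generators $f_0,\dots,f_l$ of $\mathfrak a$, with $f_0$ of least order along $G$. Among the functions $z_i$ and $f_j/f_0$ there are $g_2,\dots,g_n$ that restrict to coordinates at a general point of $G$. Thus
$$\frac{df_0}{f_0}\wedge dg_2\wedge\dots\wedge dg_n$$
has a simple pole along $G$. When each factor is written in terms of the $dz_i$, its coefficients have order at least $-d$ along $G$. Therefore $-1\ge\operatorname{ord}_GK_{Y/X}-nd$. Multiplying by $G\cdot P^{n-1}$ and summing proves the inequality.

*Step 3: $N\cdot P^{n-1}\to0$.* This is the orthogonality argument of [BDPP]. Let $\xi$ be a fixed multiple of $\pi^*\{\omega\}$ such that $\xi\pm\pi^*\alpha_{t+s}$ are nef. For $0<\lambda\le1$, apply (2.2) to
$$P+\lambda\{N\}=\big((1-\lambda)P+\lambda(\pi^*\alpha_{t+s}+\xi)\big)-\lambda\xi.$$
All intersection numbers of the nef classes $P$, $\xi$ and $\pi^*\alpha_{t+s}+\xi$ are bounded by $(2\xi)^n$. Hence, with $C$ independent of $k$,
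$$\operatorname{vol}(\alpha_{t+s})\ge P^n+n\lambda N\cdot P^{n-1}-C\lambda^2.$$
Use (4.1), let $k\to\infty$, and then let $\lambda\to0$.

Finally, $\pi^*\alpha\cdot P^{n-1}\le P^n+N\cdot P^{n-1}$ and $P^n\ge\operatorname{vol}(\alpha_t)>0$. The three steps give property 3. ∎

## 5. Proof of Theorem 3

Suppose that $c=\nu(V_0,E)-\sigma_E(\alpha)>0$. Fix a composition of smooth blow-ups $X'\to X$ on which $E$ is a divisor.

Since $\{R\}-\{T\}=c_1(K_X)$, condition (H) provides a probability measure $\mu$ on $X$ with $L^p$ density and $\operatorname{Ric}\mu=T-R$. By uniform integrability and Hölder's inequality, there are $\gamma,C>0$ such that
$$\int e^{-\gamma v}d\mu\le C\quad\text{for all $\theta_1$-psh $v$ with }\sup v=0. \tag{5.1}$$

Take $t<1/2$, and take $Y,N,P,s$ as in Proposition 4.2. Choose an exceptional $\mathbb R$-divisor $D\ge0$ and an $\omega$-psh function $\chi\le0$ such that $\pi^*(\omega+dd^c\chi)-[D]$ is a Kähler form. Choose $\eta>0$ so small that:

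- $t'=t+s+\eta\le2t$;
- $\mu\{\eta\chi<-1\}\le t$;
- the Kähler class $P+\eta(\pi^*\{\omega\}-\{D\})$ still satisfies property 3.

Let $\Omega$ be a Kähler form in this class, and define $\rho$ by
$$\pi^*\theta_{t'}+dd^c\rho=\Omega+[N]+\eta[D].$$
For every $\Omega$-psh $v$, the function $v+\rho$ is the pullback of a $\theta_{t'}$-psh function.

Viewed on $Y$, the measure $\mu$ has $L^p$ density and
$$\operatorname{Ric}\mu=\pi^*T-R',\qquad R'=\pi^*R+[K_{Y/X}].$$
Solve $\operatorname{MA}(v_0)=\mu$ with $\sup(v_0+\rho)=0$. Then $v_0+\rho\le\pi^*V_{2t}$. By (5.1), Lemma 3.2 applies with $M_0$ independent of $t$.

Since $V_0\le V_t$, property 1 shows that
$$w=\pi^*(V_0+\eta\chi)-\rho-M_0$$
extends to an $\Omega$-psh function. Lemma 3.2 gives $w\le v_0$. Moreover,
$$\nu(w,E)\ge\nu(V_0,E)-\nu(V_t,E)\ge c.$$

Choose $y$ on the strict transform of $E$, at a point where $Y\to X'$ is a local isomorphism. On the fixed manifold $X'$, positive currents in a bounded set of classes have uniformly bounded Lelong numbers. This bounds $\nu(R',y)$, and also $\nu(v,y)\le\nu(v+\rho,y)$ for all $\Omega$-psh $v$. Together with property 3, it shows that Proposition 3.1 applies with $\Lambda$ independent of $t$. So there is $\delta>0$, independent of $t$, with
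$$\delta\le\mu\{w<v_0-M_0-2\}\le\mu\{V_0<V_{2t}-1\}+t.$$
The right side tends to $0$ with $t$, because $V_{2t}\downarrow V_0$. This contradiction proves the equality.

If $\alpha$ is nef, then $V_t$ is bounded for $t>0$, so every $\sigma_E(\alpha)$ vanishes. ∎

## 6. A $\bar\partial$-lemma and the proof of Theorem 2

The following lemma is proved by the method of approximate solutions of [CDM, ZZ], which is also used in [CP]. We include a proof because [ZZ, Theorem 1.1] would require the weight $\Phi_0-\lambda\psi$ to be quasi-psh.

**Lemma 6.1.** Let $\Phi_0,\Phi_1$ be psh weights on a line bundle $F$ over $X$, with $\psi=\Phi_1-\Phi_0\le0$. Let $v$ be a smooth $F$-valued $(n,q-1)$-form, $q\geq1$, such that
$$|\bar\partial v|^2e^{-\Phi_0}\in L^1,\qquad |v|^2e^{\lambda\psi-\Phi_0}\in L^p$$
for some $\lambda>0$ and $p>1$. Then $\bar\partial v=\bar\partial x$ for some $x\in L^2(e^{-\Phi_0})$.

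*Proof.* We use two results.

First, by the equisingular approximation theorem of [DPS2], a psh weight $\Phi$ is a decreasing limit of weights $\Phi_j$ that are smooth outside proper analytic sets, with $i\partial\bar\partial\Phi_j\ge-\epsilon_j\omega$, $\epsilon_j\to0$, and $e^{-\Phi}-e^{-\Phi_j}\in L^1_{\rm loc}$. In particular $e^{\Phi_j-\Phi}\in L^1$. The theorem applies equally to positive real multiples of $\Phi$.

Second, we use [D2, Proposition 3.12]. Consider a Kähler manifold that admits some complete Kähler metric, a smooth weight $\Psi$, and a bounded smooth function $\eta>0$. Let $\mathcal B$ be the curvature operator on $(n,q)$-forms associated with
$$\eta\, i\partial\bar\partial\Psi-i\partial\bar\partial\eta-\tfrac12 i\partial\eta\wedge\bar\partial\eta. \tag{6.1}$$
If $\delta>0$ and $\mathcal B+\delta\ge0$, then every closed $L^2$ form $g$ for which the right side below is finite can be written $g=\bar\partial x+y$, with
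$$\int\Big(\frac{|x|^2}{\eta+2}+\frac{|y|^2}\delta\Big)e^{-\Psi}\le\int\langle(\mathcal B+\delta)^{-1}g,g\rangle e^{-\Psi}.$$

Approximate $\Phi_0$ and a large multiple of $\Phi_1$. This gives weights $\Phi_{0,j},\Phi_{1,j}$, smooth outside an analytic set $Z_j$, such that by Hölder's inequality
$$\mathcal G=|v|^2e^{\lambda(\Phi_{1,1}-\Phi_0)-\Phi_0}\in L^1.$$
Put
$$\Psi_j=\log(e^{\Phi_{0,j}}+e^{\Phi_{1,j}}),\qquad \psi_j=\Phi_{1,j}-\Psi_j\le0,\qquad \eta=2-e^{\psi_j}.$$
The weights $\Psi_j$ have curvature at least $-\epsilon_j\omega$ and decrease to a weight between $\Phi_0$ and $\Phi_0+\log2$. The manifold $X\setminus Z_j$ admits a complete Kähler metric. On it, the form (6.1) equals
$$(2-2e^{\psi_j})\,i\partial\bar\partial\Psi_j+e^{\psi_j}\,i\partial\bar\partial\Phi_{1,j}+\big(e^{\psi_j}-\tfrac12e^{2\psi_j}\big)\,i\partial\psi_j\wedge\bar\partial\psi_j,$$
which is at least $-2\epsilon_j\omega+\frac12e^{\psi_j}i\partial\psi_j\wedge\bar\partial\psi_j$.

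Fix $t,\delta>0$ and a cutoff $\chi$ equal to $1$ on $(-\infty,-t-1]$ and to $0$ on $[-t,\infty)$. On $\{\psi_j\ge-t-1\}$ we have
$$|v|^2e^{-\Psi_j}\le e^{\lambda(t+1)}\mathcal G. \tag{6.2}$$
Put $g_j=\bar\partial(\chi(\psi_j)v)$. For large $j$,
$$\langle(\mathcal B+\delta)^{-1}g_j,g_j\rangle\le\frac4\delta\chi(\psi_j)^2|\bar\partial v|^2+4e^{-\psi_j}\chi'(\psi_j)^2|v|^2.$$
We obtain $g_j=\bar\partial x_j+y_j$ with
$$\int\Big(\frac{|x_j|^2}4+\frac{|y_j|^2}\delta\Big)e^{-\Psi_j}\le\frac4\delta\int\chi(\psi_j)^2|\bar\partial v|^2e^{-\Phi_0}+C_t, \tag{6.3}$$
where $C_t$ is independent of $j$ and $\delta$.

To ensure here that $g_j\in L^2$, first use the Kähler metric
$$\omega+\kappa\big(i\partial\bar\partial(\Psi_j+e^{\psi_j})+\epsilon_j\omega\big)\ \ge\ \omega+\kappa e^{\psi_j}i\partial\psi_j\wedge\bar\partial\psi_j.$$
Enlarging the metric decreases the $L^2$ norms of $(n,\cdot)$-forms, so the same bound holds. Then take weak limits as $\kappa\to0$.

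We now have
$$\bar\partial v=\bar\partial\big(x_j+(1-\chi(\psi_j))v\big)+y_j.$$
This equation extends across $Z_j$, since the forms are locally $L^2$. By (6.2) and (6.3) we may take weak limits as $j\to\infty$. We get $\bar\partial v=\bar\partial x+y$, with $x,y\in L^2(e^{-\Phi_0})$ and
$$\int|y|^2e^{-\Phi_0}\le8\int_{\{\psi\le-t+\log2\}}|\bar\partial v|^2e^{-\Phi_0}+2\delta C_t.$$
Choosing $t$ large and then $\delta$ small shows that $\bar\partial v$ lies in the closure of the range of $\bar\partial$ on $L^2(e^{-\Phi_0})$. This $L^2$ complex computes the finite-dimensional spaces $H^\bullet(X,K_X\otimes F\otimes\mathcal I(\Phi_0))$ [D1]. Its range is therefore closed. ∎

In both applications we take $F=L-K_X$. Write $\varphi$ for the local potential of $\theta+dd^cV_0$, and normalize $\varphi_R\le\varphi$. By the $\partial\bar\partial$-lemma, $F$ carries the psh weights
$$\Phi_0=(m-1)\varphi+\varphi_T,\qquad \Phi_1=(m-1)\varphi_R+\varphi_T. \tag{6.4}$$

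**Proof of Theorem 2.** By Theorem 3 and Skoda's theorem, $e^{-\varphi}\in L^a_{\rm loc}$ for every finite $a$. Strong openness and Hölder's inequality give $\mathcal I(\Phi_0)=\mathcal I(T)$. For $\lambda=1/(m-1)$, the function
$$e^{\lambda\psi-\Phi_0}=e^{\varphi_R-\varphi_T-m\varphi}$$
lies in $L^{p'}_{\rm loc}$ for some $p'>1$.

Let $q\ge1$. Using a partition of unity, represent a class in $H^q(X,L\otimes\mathcal I(T))$ by a smooth form in $L^2(e^{-\Phi_0})$. If the class vanishes in $H^q(X,L)$, this form equals $\bar\partial v$ with $v$ smooth. By Lemma 6.1 the class is zero. Thus $H^q(X,L\otimes\mathcal I(T))\to H^q(X,L)$ is injective, and the long exact sequence finishes the proof. ∎

## 7. Proof of Theorem 1 and Corollary 4

Put $\Delta=S+B$ and $T=[\Delta]+\Theta$. Choose a current $R\in\alpha$ with $R\ge\varepsilon[S]$, and let $s_S$ be a local equation of $S$.

Give $L$ a smooth metric of curvature $m\theta$. Every nonzero global section $U$ satisfies $\frac1m\log|U|^2\le V_t+O(1)$. This proves (a)$\Rightarrow$(b). The implication (b)$\Rightarrow$(c) is trivial.

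### (b) implies (a)

Fix a large integer $k$. Put $\mathfrak a=\mathcal I(kV_0)$ and $\varphi_k=\frac1k\log|\mathfrak a|^2$. Let $\pi:Y\to X$ be a log resolution of $\Delta$ and $\mathfrak a$, and write
$$\mathfrak a\mathcal O_Y=\mathcal O(-F),\quad F=\sum f_jD_j,\qquad K_Y+\Delta_Y=\pi^*(K_X+\Delta),\quad\Delta_Y=\sum d_jD_j.$$
All $d_j$ are at most $1$, and $\pi(D_j)\subset S$ when $d_j=1$.

*Step 1: a pointwise bound on $S$.* By (2.1) and Theorem 3,
$$f_j/k\le\nu(V_0,D_j)=\lim_{t\downarrow0}\nu(V_t,D_j).$$
There are finitely many $D_j$. So for each $\kappa\in(0,1)$ and all small $t>0$, we have $V_t\le(1-\kappa)\varphi_k+O(1)$. If $\sigma_{S_i}(\alpha)=0$, restriction to $S_i$ gives
$$\sigma_G(\alpha\|S_i)\ge\tfrac1k\operatorname{ord}_G(\mathfrak a\mathcal O_{S_i}).$$
On the other components $u$ vanishes. Applying (b) on principalizations of the ideals $\mathfrak a\mathcal O_{S_i}$, we get
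$$|u|^2\le Ce^{m\varphi_k}\quad\text{locally on }S. \tag{7.1}$$

*Step 2: local lifts.* Put $m'=m-\frac13$. Let $S'$ be the sum of those $D_j$ with $d_j=1$ and $f_j=0$. Define
$$M=\Big\lfloor\Delta_Y+\frac{m'}kF\Big\rfloor,\qquad \mathcal J_0=\pi_*\mathcal O(-M)\ \subset\ \mathcal J_1=\pi_*\mathcal O(S'-M)\ \subset\ \mathcal O_X.$$
Since $-F$ is $\pi$-nef, relative Kawamata–Viehweg vanishing [Na] gives $R^1\pi_*\mathcal O(-M)=0$. Hence
$$\mathcal J_1/\mathcal J_0=\pi_*\mathcal O_{S'}(S'-M).$$

A divisor $D_j$ has positive coefficient in $M-S'$ only if $f_j>0$. By (7.1), on each component of $S'$ the order of $\pi^*u$ along such a $D_j$ is at least $mf_j/k>m'f_j/k$. Being an integer or infinite, this order is at least $\lfloor d_j+m'f_j/k\rfloor$. Expanding in snc coordinates, we see that $\pi^*u|_{S'}$ is a section of $\pi^*L\otimes\mathcal O_{S'}(S'-M)$.

It therefore has local lifts $u_l\in L\otimes\mathcal J_1$ on an open cover of $X$, and their differences lie in $L\otimes\mathcal J_0$. Each $u_l$ restricts to $u$ on every $S_i$. This is clear if the strict transform of $S_i$ lies in $S'$. Otherwise $\mathfrak a$ vanishes on $S_i$, and so do both $u_l$ and $u$.

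*Step 3: integrability.* Fix $p>1$ and $0<a<m'$, and put $\vartheta=a/m'$. Suppose that $g\ge0$ satisfies $g\in L^p$ and $ge^{-m'\varphi_k}\in L^1$ locally. Write
$$ge^{-a\varphi-\varphi_\Theta}=(ge^{-m'\varphi_k})^{\vartheta}\cdot g^{1-\vartheta}\cdot e^{a(\varphi_k-\varphi)}\cdot e^{-\varphi_\Theta}.$$
The third factor lies in $L^{k/a}$ by (2.1), and the fourth lies in every $L^r$ with $r$ finite. So the product lies in $L^{p'}$ for some $p'>1$, provided that
$$\vartheta+\frac{1-\vartheta}p+\frac ak<1.$$
This holds for large $k$. We apply it in two cases:

- $h\in\mathcal J_0$, $g=|h|^2e^{-\varphi_\Delta}$ and $a=m-1$;
- $h\in\mathcal J_1$, $g=|h|^2|s_S|^{2\varepsilon/3}e^{-\varphi_\Delta}$ and $a=m-\frac23$.

In both cases $ge^{-m'\varphi_k}\in L^1$, by a change of variables on $Y$. Also $g\in L^p$ for some $p>1$ independent of $k$, because $\mathcal J_0\subset\mathcal O(-S)$ and $\lfloor B\rfloor=0$.

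Take the weights (6.4) and $\lambda=1/(3(m-1))$. Since $e^{\varphi_R}\le C|s_S|^{2\varepsilon}$, we conclude for large $k$ that
$$|h|^2e^{-\Phi_0}\in L^1\quad(h\in\mathcal J_0),\qquad |h|^2e^{\lambda\psi-\Phi_0}\in L^{p'}\quad(h\in\mathcal J_1).$$

*Step 4: gluing.* Let $(\rho_l)$ be a partition of unity and put $v=\sum\rho_lu_l$. By Step 3, Lemma 6.1 applies with $q=1$. It gives $x\in L^2(e^{-\Phi_0})$ such that $U=v-x$ is holomorphic. Locally, $U-u_l$ lies in $L\otimes\mathcal I(\Phi_0)\subset L\otimes\mathcal O(-S)$. Hence $U|_S=u$.

### (c) implies (b)

This is a comparison of discrepancies of the kind familiar from the minimal model program. Fix $t>0$ and a component $S_i$ with $\sigma_{S_i}(\alpha)=0$ and $u|_{S_i}\ne0$.

The class $\{\Theta\}$ is nef by Demailly's regularization. So for small $\eta>0$, the big class $\alpha_t$ is the sum of $K_X+(1-\eta)S+B$ and a Kähler class. Such a class has a log terminal model by [HX, Theorem 1.1]. For projective $X$, take $\{\omega\}$ ample and use [BCHM] instead.

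Explicitly, there is a bimeromorphic contraction $\phi:X\dashrightarrow X'$ onto a normal $\mathbb Q$-factorial space. On a common log resolution $p:W\to X$, $q:W\to X'$ with $p$ projective,
$$p^*\alpha_t=q^*\alpha'+\{N\}.$$
Here $\alpha'$ is nef, and $N\ge0$ is $q$-exceptional and contains the strict transforms of all divisors contracted by $\phi$.

Since $N$ is effective and exceptional, every positive current in $p^*\alpha_t$ dominates $[N]$. Hence the strict transform $S_W$ of $S_i$ is not contained in $N$, and $\phi$ does not contract $S_i$. For every $G$ over $S_i$ we have
$$\nu(V_{2t}|_{S_i},G)\le\operatorname{ord}_G(N|_{S_W})\le\sigma_G(\alpha\|S_i). \tag{7.2}$$
The second inequality follows from the domination just noted. For the first, choose a $p$-exceptional $D\ge0$ with $p^*\{\omega\}-\{D\}$ Kähler. Then $p^*\alpha_{t+\kappa}-\{N+\kappa D\}$ is Kähler for $\kappa>0$, and we let $\kappa\to0$.

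Define $\Delta_W$ and $\Delta'_W$ by
$$K_W+\Delta_W=p^*(K_X+\Delta),\qquad K_W+\Delta'_W=q^*(K_{X'}+\phi_*\Delta).$$
The negativity lemma [Wa, Lemma 1.3] says that, for a proper bimeromorphic morphism of normal spaces, a relatively anti-nef divisor is effective if its pushforward is effective. The divisor $\Delta_W-N-\Delta'_W$ is $q$-exceptional. Over $X'$ it is numerically equivalent to $-p^*\{\Theta+t\omega\}$. It is therefore effective.

Let $S''$ be the normalization of $q(S_W)$, and let $G\subset S_W$ be a prime divisor not contracted over $S''$. The coefficient of $G$ in $(\Delta'_W-S_W)|_{S_W}$ is a coefficient of the different, so it is nonnegative. Its coefficient in $(\Delta_W-S_W)|_{S_W}$ is $b_G$. Thus $\operatorname{ord}_G(N|_{S_W})\le b_G$.

By (7.2) and (c), the divisor
$$\tfrac1m\operatorname{div}(p^*u|_{S_W})-N|_{S_W}$$
has effective pushforward to $S''$. Its class is $(q^*\alpha'-tp^*\{\omega\})|_{S_W}$, which is anti-nef over $S''$. So this divisor is effective. By (7.2), $\operatorname{ord}_Gu\ge m\,\nu(V_{2t}|_{S_i},G)$ for every $G$ over $S_i$. Letting $t\to0$ gives (b). ∎

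### Proof of Corollary 4

Take a projective log resolution $\pi:X\to Z$ and write
$$K_X+S+B=\pi^*(K_Z+\Delta)+E,$$
where $E\ge0$ is exceptional and has no component in common with $S+B$. Then $mE$ is integral and $\pi(S)=W$. Also $\pi^*D+E\ge\varepsilon S$ for some $\varepsilon>0$. So Theorem 1 applies to $L=\pi^*(m(K_Z+\Delta))+mE$.

For $t>0$, the class $\alpha_t$ contains the sum of $[E]$ and a Kähler form. Hence $\sigma_{S_i}(\alpha)=0$ and $\sigma_G(\alpha\|S_i)\le\operatorname{ord}_G(E|_{S_i})$. For a section $u$ on $W$, the section $\pi^*u\otimes s_{mE}|_S$ therefore satisfies (b), and it extends to $X$.

Since $E$ is exceptional, the extension has the form $\pi^*U\otimes s_{mE}$ for a section $U$ on $Z$. Since $W=\pi(S)$ is reduced, $U|_W=u$. ∎
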